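\documentclass[12pt,oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
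\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}

\title[Character varieties in all Lie types]{Mapping class group action on the cohomology of character varieties in all Lie types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a reductive group $G$ with connected centre, we compute the cohomology of a generic $G$-character variety, graded by weight, as a virtual representation of the mapping class group. The answer is a sum, over endoscopic groups and Lusztig's families, of Euler products built from the cohomology of Hurwitz spaces. For $G_2$, $F_4$ and $E_8$, covers with Galois groups $S_3$, $S_4$ and $S_5$ appear. The proof localizes traces in the Hecke category to the periodic orbits of a surface diffeomorphism.
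\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected complex reductive group with connected centre, for instance any adjoint simple group. Fix a maximal torus $T$ with Lie algebra $\ft$, root system $\Phi$ and Weyl group $W$. Put $r=\dim T$, $z=\dim Z(G)$ and $\nu=|\Phi|/2$. Let $\Sigma$ be a closed oriented surface of genus $g$, and let $P=\{p_1,\dots,p_n\}\subset\Sigma$ be nonempty, with $\chi:=2-2g-n<0$.

Choose $\sigma_1,\dots,\sigma_n\in T$, each with centralizer $T$, whose product lies in $[G,G]$. We assume that they are \emph{generic}: no product $\prod_i w_i(\sigma_i)$ with $w_i\in W$ lies in the derived group of a proper Levi subgroup containing $T$. With $\gamma_i$ a loop around $p_i$, the quotient stack
$$\fM:=\{\phi\in\Hom(\pi_1(\Sigma\setminus P),G):\phi(\gamma_i)\text{ is conjugate to }\sigma_i\}/G$$
is smooth of dimension $-\chi\dim G-nr+z$ \cite{GKNW}. For adjoint $G$ it has the rational cohomology of the character variety. The pure mapping class group $\Mod(\Sigma,P)$ acts on $H^*(\fM,\CC)$, preserving the weight filtration. This paper determines the series
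$$\mathsf E(\fM):=\sum_{i,w}(-1)^i\,[\Gr^W_wH^i(\fM,\CC)]\,t^{w/2},$$
whose coefficients lie in the Grothendieck group of finite-dimensional representations of $\Mod(\Sigma,P)$.

The statement uses the following data, attached by Lusztig to a two-sided cell $c$ of a reflection subgroup $W'\subset W$: an integer $a_c$, a family $\Irr_c\subset\Irr W'$, a finite group $\Gamma_c$ (a product of symmetric groups of degree at most $5$), and a semisimple tensor category $J_c$. The Drinfeld centre $\cZ_c$ of $J_c$ is the category of conjugation-equivariant vector bundles on $\Gamma_c$ \cite{BFO}, twisted by a $3$-cocycle for the exceptional cells of $E_7$ and $E_8$ \cite{Os}.

Let $I_c\in\cZ_c$ be the object induced from the unit of $J_c$. The Springer action decomposes it as $I_c=\bigoplus_{E\in\Irr_c}E\otimes m_E$, where the $m_E$ are distinct simple objects with trivial twist (Lemma \ref{lem: mE} and Theorem \ref{thm: cell}). Set
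$$\beta_E(t):=\sum_j\dim\Hom_{W'}(E,\Sym^j\ft)\,t^j,\qquad A_c(t):=t^{-a_c}\sum_{E\in\Irr_c}\beta_E(t)\,m_E .$$
Then $A_c=1+\bar A_c$, where $\bar A_c$ is a positively graded object of $\cZ_c$.

Given objects of $\cZ_c$ placed at distinct points of $\Sigma$, Dijkgraaf--Witten theory provides a finite-dimensional vector space. In the untwisted case, an element of this space assigns to each $\Gamma_c$-cover of $\Sigma$ branched at these points, compatibly with isomorphisms, a vector in the tensor product of the fibres over its local monodromies. Placing $I_c$ at each point of $P$ and $\bar A_c$ at $j$ moving points gives a graded local system $\cV_j$ on the ordered configuration space. We define the \emph{Euler product}
$$\EE_c:=\sum_{j\ge0}\sum_i(-1)^i\big[H^i_c(\Conf_j(\Sigma\setminus P),\cV_j)^{S_j}\big],$$
a power series in $t$. Its terms are pieces of the cohomology of Hurwitz spaces of $\Gamma_c$-covers of $\Sigma$.

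Finally, consider the poset of subsystems $\Psi\subset\Phi$ such that $\Psi^\vee$ is closed in $\Phi^\vee$, with M\"obius function $\mu$. Let $W_\Psi$ be the Weyl group of $\Psi$, and put
$$\alpha_\Psi:=\sum_{\Psi'\supset\Psi,\ \operatorname{rk}\Psi'=\operatorname{rk}\Phi}\mu(\Psi,\Psi')\,\big|(X_*(T)/\ZZ\Psi'^\vee)_{\rm tors}\big| .$$

\begin{theorem}\label{thm: intro}
As graded virtual representations of $\Mod(\Sigma,P)$,
$$\mathsf E(\fM)=(1-t)^{z-nr}\sum_\Psi\alpha_\Psi\,[W:W_\Psi]^{n-1}\sum_{c\subset W_\Psi}t^{(2g-2+n)(\nu-a_c)}\,\EE_c .$$
\end{theorem}

The trace of a mapping class $\varphi$ on $\EE_c$ is a dynamical zeta function. It is the Dijkgraaf--Witten invariant of the mapping torus in which the punctures are coloured by $I_c$, and each other periodic orbit, of period $k$ and index $\pm1$, is coloured by $A_c(t^k)^{\pm1}$ (Proposition \ref{prop: zeta}).

For general linear groups, $\Gamma_c$ is trivial and $A_c=\prod_h(1-t^h)^{-1}$, where $h$ runs over the hook lengths of a partition. The trace is then $\prod_h\det(1-t^h\varphi\mid H^1(\Sigma))(1-t^h)^{n-2}$. For $G_2$, the middle cell has $\Gamma_c=S_3$ and
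\begin{equation}\label{eq: G2}
A_c=\frac{1+t^4+(t+t^3)\,\tau+t^2(\kappa+\kappa')}{(1-t^2)(1-t^6)} .
\end{equation}
Here $\tau$ and $\kappa$ are the trivial line bundles on the transpositions and on the $3$-cycles, and $\kappa'$ is the two-dimensional representation placed at the identity. Nonabelian covers and branched covers both survive in the cohomology.

\begin{corollary}\label{cor: intro}
Let $(G,\Gamma,\ell,h)$ be $(G_2,S_3,3,5)$, $(F_4,S_4,3,20)$ or $(E_8,S_5,5,104)$, and let $g\ge1$. Call an irreducible representation of $\Mod(\Sigma,P)$ \emph{exotic} if some Dehn twist has an eigenvalue on it whose order is finite and divisible by $\ell$.
\begin{enumerate}
\item The exotic part of $\mathsf E(\fM)$ equals that of $(1-t)^{-nr}t^{h(2g-2+n)}\EE_c$, where $c$ is the cell with $\Gamma_c=\Gamma$. In particular, every exotic constituent of the permutation representation on $\Hom(\pi_1\Sigma,\Gamma)/\Gamma$ occurs in $H^*(\fM)$, and such constituents exist.
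\item If $G=G_2$, $n=1$ and $g\ge2$, the kernel of the action on $H^*(\fM)$ is not commensurable with the kernel of the action on the homology of any finite characteristic unbranched cover of $\Sigma$.
\end{enumerate}
\end{corollary}

The earlier descriptions of the action that we know of concern type $A$. For twisted $\mathrm{GL}_m$ character varieties, Markman's generators \cite{Ma} show that it factors through $\mathrm{Sp}_{2g}(\ZZ)$. Larsen put the endoscopic decomposition of Maulik and Shen \cite{MS} into families and obtained the following result, which was our starting point.

\begin{fact}[\cite{La}]
For the twisted $\mathrm{SL}_m$ character variety, the kernel of the action on cohomology is commensurable with the kernel of the action on $H^1$ of the mod $m$ homology cover of $\Sigma$.
\end{fact}

Both results rest on tautological generation. For other groups, what was known is the number of points over finite fields, which is the value of $\mathsf E(\fM)$ at $\varphi=1$. It was computed from the Frobenius formula in \cite{HRV,HLRV} for general linear groups, and by Giannini, Kamgarpour, Nam and Whitbread \cite{GKNW} under our hypotheses. The M\"obius inversion defining $\alpha_\Psi$ follows their work. Theorem \ref{thm: intro} is thus an equivariant Frobenius formula. By Su's recent $P=W$ theorem \cite{Su}, which we do not use, its grading is also the perverse grading of the Hitchin system.

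The theorem has two limitations. It concerns the alternating sum, so it does not see constituents that cancel between even and odd degrees of the same weight. It also assumes a connected centre and regular monodromy, so it does not contain Larsen's theorem.

Our proof stays on the Betti side. A triangulation of $\Sigma$ expresses the cohomology of a stack of flagged local systems as a contraction of tensors in the Hecke category. This is in the spirit of the character field theory of Ben-Zvi, Gunningham and Nadler \cite{BN,BGN}; see \cite{HRW} for a similar derived gluing of polygons. In the subquotient attached to a cell $c$, the lowest weight parts of these tensors are the Turaev--Viro data of $J_c$. The new point is that any excess weight is conserved and moves with the surface. On a fine triangulation, it can therefore contribute to a trace only along short periodic orbits. We prove this in \S\ref{sec: local}. In \S\ref{sec: euler} we determine the contribution of an orbit by comparison with the ordinary Frobenius formula, and deduce Theorem \ref{thm: intro}.

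\section{Localizing traces to periodic orbits}\label{sec: local}

Until \S\ref{subsec: back}, $G$ is a split connected reductive group, with arbitrary centre, over a finite field $\FF_q$ of large characteristic.

\subsection{Set-up and notation}
Fix a Borel subgroup $B\supset T$, and put $b=\dim B$ and $\fB=B\backslash G/B$. Identify $\overline{\mathbb Q}_\ell$ with $\CC$. We work in stable $\infty$-categories of mixed complexes, with all $\Hom$ complexes graded by Frobenius weight, as in \cite{HL}. For an endomorphism $u$ of a graded complex $V$, write
$$\Tr(u\mid V):=\sum_{i,w}(-1)^i\tr(u\mid H^i(V)_w)\,v^w,\qquad t=v^2 .$$
Our complexes will be dual to compactly supported cohomology, so point counts correspond to $t=1/q$.

Let $\cH$ be the ind-completed graded category of sheaves on $\fB$, with convolution $*$ and unit $\one$. The corresponding category on $\fB^m$ is $\cH^{\otimes m}$. The category $\cH$ is generated by the intersection complexes $B_x$, $x\in W$. We place $B_x$ in degree $0$ on $BxB$ and Tate twist it by half the length of $x$. We use the following facts.

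\begin{enumerate}
\item[(A)] Convolutions of the $B_x$ are sums of twists and even shifts of the $B_y$. The spaces $\Hom^*$ between them are pure and lie in even degrees, with Frobenius eigenvalue $q^{w/2}$ in weight $w$. The space $\Hom^*(B_x,B_y)$ has weights $\ge0$, and in weight $0$ there are only multiples of identity maps. Each $B_x$ has a dual $B_x^\vee$, which is an even shift of $B_{x^{-1}}$.

\item[(B)] The space $\Hom^*(B_x,\one)$ has weights $\ge a(x)$. Its part of weight $a(x)$ is a line if $x$ is a Duflo involution, and is zero otherwise. If $x_1,\dots,x_m\in c$, then a summand $B_y$ of $B_{x_1}*\dots*B_{x_m}$ either has $a(y)>a_c$, or has $y\in c$ and is twisted by a weight of absolute value at most $(m-1)a_c$. The extreme summands define the tensor product of $J_c$. See \cite[\S\S13--15, 18]{Lu2} and \cite[Lemma 1.4]{Lu3}.

\item[(C)] The category $J_c$ is an indecomposable multi-fusion category, whose unit is the sum of the $B_d$ over the Duflo involutions $d\in c$. It is Morita equivalent to the category of $\Gamma_c$-graded vector spaces, with a nontrivial associator for the exceptional cells \cite{BFO,Os}.

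\item[(D)] For $E\in\Irr W$ let $R_E=|W|^{-1}\sum_w\operatorname{sgn}(w)\tr(w,E)R_{T_w}(1)$. These class functions on $G(\FF_q)$ are orthonormal. For a unipotent character $\rho$, the number $\langle R_E,\rho\rangle$ is independent of $q$, and
\begin{equation}\label{eq: degree}
d_\rho:=\frac{q^b\rho(1)}{|G(\FF_q)|}=\sum_E\langle R_E,\rho\rangle\,\beta_E(t),\qquad t=1/q .
\end{equation}
If $\rho$ corresponds to a constituent of the cell module of $c$ over the Hecke algebra, then $\langle R_E,\rho\rangle=0$ for $E\notin\Irr_c$, and $d_\rho$ has order exactly $a_c$ in $t$. The special representation $E_0\in\Irr_c$ has $\beta_{E_0}=t^{a_c}+\cdots$, and $\beta_E$ has higher order for the other members of $\Irr_c$. The dimension of $E_0$ is the number of Duflo involutions in $c$. See \cite[Chapters 4, 5, 12]{Lu1}.
\end{enumerate}

A \emph{marked surface} is a compact oriented surface $Q$ with a finite set of \emph{vertices} that meets every component and every boundary circle. The vertices cut $\partial Q$ into \emph{sides}. Let $\chi_Q$ be the Euler characteristic of $Q$ with its vertices removed. A \emph{decomposition} of $Q$ is a cell decomposition with exactly these vertices; monogons and digons are allowed. Any two decompositions are related by adding and removing edges between distinct faces.

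Following \cite{FG}, let $\cX(Q)$ be the stack of $G$-local systems on $Q$ minus its interior vertices, with a flat $B$-reduction near each vertex. If $Q$ has $m$ sides, relative position along them gives a map $\pi:\cX(Q)\to\fB^m$. We put
$$M_Q:=(\mathbb D\pi_!\CC)[2b\chi_Q](b\chi_Q)\in\cH^{\otimes m},$$
and write $M_Q(X_1,\dots,X_m)=\Hom(X_1\boxtimes\dots\boxtimes X_m,M_Q)$. For a closed surface $\Sigma$ with vertex set $P$, this is a graded complex, which we denote by $V(\Sigma,P)$. It is the normalized dual of $R\Gamma_c(\cX(\Sigma,P))$.

\begin{lemma}\label{lem: glue}
If $Q$ is a polygon, then $M_Q(X_1,\dots,X_m)=\Hom(X_1*\dots*X_m,\one)$. Gluing two sides of a marked surface applies to $M_Q$ a pairing $\ev$ on $\cH\otimes\cH$, and $\ev(B_x,Y)=\Hom(B_x^\vee,Y)$.
\end{lemma}

\begin{proof}
For a polygon, $\cX(Q)$ is the fibre of the $m$-fold convolution map over the identity stratum $\mathrm{pt}/B\subset\fB$. The first claim follows by base change and duality. Gluing replaces $\cX(Q)$ by $\cX(Q)\times_{\fB^2}\fB$, where $\fB\to\fB^2$ is $g\mapsto(g,g^{-1})$. By base change, it acts on $M_Q$ by $!$-restriction followed by global sections. This defines $\ev$. Gluing on a digon changes nothing, so the first claim for $m=2$ gives the formula for $\ev$.
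\end{proof}

Computing the contractions by bar complexes, we see from (A) that Frobenius has eigenvalue $q^{w/2}$ on the weight $w$ part of $V(\Sigma,P)$.

\subsection{Preparatory steps}
Order the two-sided cells so that $a_c$ is nonincreasing. For an initial segment $I$, the $B_x$ with $x\in I$ generate a two-sided ideal $\cH_I$, stable under duality. Let $p_I:\cH\to\cH_I$ be the right adjoint to the inclusion.

\begin{lemma}\label{lem: slide}
Let $Q$ be connected, with at least one side. Applying $p_I$ to one factor of $M_Q$ has the same result as applying it to all factors.
\end{lemma}

\begin{proof}
Let $Q$ be a polygon. Applying $p_I$ to the first factor gives a colimit of objects $B_x\boxtimes M_Q(B_y,-,\dots,-)$ with $x,y\in I$. Evaluating all but one of the remaining factors on generators gives the dual of a product containing $B_y$, which lies in $\cH_I$. So the colimit lies in $\cH_I^{\otimes m}$, as required. The general case follows by gluing, since $\ev(p_IX,Y)=\ev(p_IX,p_IY)=\ev(X,p_IY)$.
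\end{proof}

Fix a cell $c$, and write $a=a_c$, $J=J_c$ and $\cZ=\cZ_c$. Let $I$ be the initial segment ending with $c$, and let $I'=I\setminus c$. Put $\cH_c=\cH_I/\cH_{I'}$, identified with the right orthogonal of $\cH_{I'}$ in $\cH_I$. For connected $Q$, let $M_Q^c\in\cH_c^{\otimes m}$ be the cone of $p_{I'}M_Q\to p_IM_Q$. By the lemma, these objects again compose under gluing.

For a closed connected surface, we define $V_I$ and $V_c$ by cutting along a nonempty system of disjoint arcs between vertices, projecting, and gluing back. Adding arcs induces equivalences, and the arc complex is contractible \cite{Ha}. Hence the $V_I$ form a filtration of $V(\Sigma,P)$, with graded pieces $V_c(\Sigma,P)$, that is natural under homeomorphisms. For a disconnected surface, $V_c$ is the tensor product over the components.

For $J$ with a pivotal structure, the \emph{string-net space} of $Q$ can be computed from any decomposition. It is the sum, over colourings of the interior edges by elements of $c$, of the tensor product over the faces of the spaces $\Hom_J(x_1\otimes\dots\otimes x_m,1)$. An interior vertex is a puncture, and corresponds to an insertion of $I_c\in\cZ$; see \cite{Ki}.

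\begin{prop}\label{prop: lowest}
For $x_1,\dots,x_m\in c$, the complex $M_Q^c(B_{x_1},\dots,B_{x_m})$ has finite-dimensional cohomology in each weight, and its weights are at least $a(2\chi_Q-m)$. The part of this lowest weight lies in even degrees. It is the string-net space of $Q$ for a pivotal structure on $J$, compatibly with gluing.
\end{prop}

\begin{proof}
For a polygon, Lemma \ref{lem: slide} identifies the complex with
$$\Hom_{\cH/\cH_{I'}}\big(B_{x_1},(B_{x_2}*\dots*B_{x_m})^\vee\big).$$
For $x\in c$, the complex $\Hom_{\cH/\cH_{I'}}(B_x,Y)$ is computed by a normalized bar complex. Apart from $\Hom^*(B_x,Y)$, its terms are
$$\Hom^*(B_x,B_{y_1})\otimes\Hom^*(B_{y_1},B_{y_2})\otimes\dots\otimes\Hom^*(B_{y_j},Y),\qquad y_i\in I',$$
with every factor but the last taken in positive weight. These terms have positive weight if $Y=B_y$ with $y\in c$. By (B), they have weight greater than $a$ if $Y=\one$. In both cases only finitely many of them contribute to a given weight.

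Now (A) and (B) show that the weights are at least $(2-m)a$, and that the part of this weight is $\Hom_J(x_1\otimes\dots\otimes x_m,1)$. On these parts, gluing two polygons is composition of morphisms. The rotations of polygons are compatible with gluing, so they define a pivotal structure on $J$ \cite[\S5]{BD}.

The same bar complex shows that $\ev$ has weights $\ge0$ on $\cH_c$, and that in weight $0$ it pairs $x$ with $x^{-1}$. So lower bounds for weights add under gluing, and the lowest weight parts glue as string-net spaces do.
\end{proof}

\begin{remark}\label{rem: spherical}
This pivotal structure differs from the standard one given by (C) by an invertible object $\zeta\in\cZ$ whose underlying object is the unit of $J$. All invertible objects of $\cZ$ have order at most $2$, so our structure is also spherical.

The difference does not affect the invariants of links in closed $3$-manifolds coloured by summands of tensor powers of $I_c$. Indeed, let $s(X)=\pm1$ be the monodromy of $X$ with $\zeta$; it is trivial on $I_c$ and on $\zeta$. In the surgery formula, the term with colours $X_i$ and framings $f_i$ changes by $\prod s(X_i)^{f_i}$. Tensoring the colours on a characteristic sublink with $\zeta$ absorbs this sign.
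\end{remark}

\subsection{Adding punctures}
We may allow further punctures, which are not vertices, and \emph{label} each of them by a complex on the adjoint quotient $G/G$. The label is pulled back along the monodromy before taking $\pi_!$. The skyscraper sheaf $\delta_1$ at the identity has the effect of filling the puncture. The Grothendieck--Springer sheaf
$$\cK:=(B/B\to G/G)_!\CC[2b](b)$$
has the effect of making it a vertex. We only use labels obtained from these two by taking summands, twists and cones, so Lemma \ref{lem: slide} continues to hold.

We normalize the Springer action on $\cK=\bigoplus_EE\otimes\cK_E$ so that $W$ acts in the usual way on $\Hom^*(\delta_1,\cK)=H^*(\mathrm{pt}/B)=\Sym\ft^*$. Then $\cK_E$ has trace function $q^{-b}R_E$ \cite{Lu4}. In this way $\CC[W]$ acts at each interior vertex. It also acts on $V_c$ whenever the component contains another vertex, since we may then cut along arcs that avoid the given one.

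Consider a digon containing one labelled puncture. For the labels $\delta_1$ and $\cK$, the lowest weight part of $M^c$ is the kernel of the identity functor of $J$ and of the functor $I_c\otimes-$, respectively. The weights are $0$ and $-2a$. Maps of labels commute with gluing a triangle to either side of the digon. They therefore induce maps of $J$-bimodule endofunctors of $J$, that is, morphisms in $\cZ$. In particular $W$ acts on $I_c$, and we define $m_E$ by $I_c=\bigoplus_EE\otimes m_E$. Like all summands of $I_c$, the $m_E$ have trivial twist.

\begin{lemma}\label{lem: mE}
We have $m_E=0$ for $E\notin\Irr_c$, and $m_{E_0}=1$. Moreover, there are a Duflo involution $d\in c$, an idempotent $e_0\in\CC[W]$ and a map $\delta_1\to e_0\cK[2a](a)$ with the following properties.
\begin{enumerate}
\item The idempotent $e_0$ projects $I_c$ onto the unit summand of the object induced from $B_d$.
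\item The map induces an isomorphism on the lowest weight parts of the labelled digons.
\end{enumerate}
\end{lemma}

\begin{proof}
Convolution with $\cK_E$ acts on the cell module of $c$. On the constituent corresponding to $\rho$ it acts by the scalar $\langle R_E,\rho\rangle/d_\rho$. By (D), this scalar equals
$$t^{-a}\Big(\frac{\langle R_E,\rho\rangle}{\langle R_{E_0},\rho\rangle}+O(t)\Big).$$
The coefficient of $t^{-a}$ in the matrix of this operator is multiplication by the class of $m_E$ in $K(J)$. This class is central in the semisimple algebra $K(J)\otimes\CC$. Its eigenvalues are all $0$ if $E\notin\Irr_c$, and all $1$ if $E=E_0$. So $m_E=0$ in the first case, and the underlying object of $m_{E_0}$ is the unit of $J$. In particular $m_{E_0}$ is simple.

Let $\xi\in\ft^*$ be an ample class on the flag variety. Then $\xi^a$ defines a map $\delta_1\to\cK[2a](a)$, and hence a morphism $I_c\to1$. We claim that this morphism is nonzero.

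Cut the punctured digon into two triangles, along two edges ending at the puncture. The locus of trivial monodromy is the diagonal in the fibre product of the stacks of the two triangles. Restriction to it is the counit of an adjunction, that is, composition. Thus our map is
$$\Hom^*(B_w,B_x*B_y)\otimes\Hom^*(B_x*B_y,B_w)\to\End^*(B_w),\qquad u\otimes u'\mapsto u'\xi^au,$$
where $\xi$ acts through the middle flag. Choose $x,y,w\in c$ such that $w$ occurs in $x\otimes y$ in $J$. The class $\xi$ is relatively ample for the convolution map. By relative hard Lefschetz (used in the same way in \cite{EW}), there are $u,u'$ of weight $-a$ with $u'\xi^au=\mathrm{id}$. The identity survives in $\cH_c$, which proves the claim.

By (D), the only member of $\Irr_c$ occurring in $\Sym^a\ft^*$ is $E_0$. Hence our morphism factors through $E_0\otimes m_{E_0}$, and $m_{E_0}=1$. The multiplicity of the unit in $I_c$ is the number of Duflo involutions, which is $\dim E_0$. So $\End(E_0)\subset\CC[W]$ acts as the full endomorphism algebra of this isotypic part, and by zero elsewhere. Choose $d$ such that our morphism is nonzero on the corresponding unit summand, and let $e_0\in\End(E_0)$ be the projector onto it.
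\end{proof}

Let $\Sigma$ now be closed and possibly disconnected, with vertex set $P$, and let $f$ be an orientation-preserving homeomorphism preserving $P$. Let $\eps=(\eps_p)_{p\in P}$ be idempotents of $\CC[W]$, constant along the orbits of $f$. We require $\eps_p=1$ if $p$ is the only vertex on its component. Define the normalized trace
$$\mathsf L_c(P,f,\eps):=t^{-a\chi(\Sigma\setminus P)}\Tr\big(f\eps\mid V_c(\Sigma,P)\big)\in\CC[[v]] .$$
The next result says that long orbits of vertices can be added at no cost.

\begin{prop}\label{prop: erase}
Let $S\subset\Sigma\setminus P$ be a finite union of $f$-orbits, each of length greater than $N$. Extend $\eps$ to $S$ by $e_0$. Then
$$\mathsf L_c(P\cup S,f,\eps)\equiv\mathsf L_c(P,f,\eps)\pmod{v^{N+1}} .$$
\end{prop}

\begin{proof}
Regard the points of $S$ as labelled punctures. The two sides are the traces for the labels $\cK'=e_0\cK[2a](a)$ and $\delta_1$, respectively. Let $\mathcal C$ be the fibre of $\delta_1\to\cK'$.

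The complex with labels $\delta_1$ has a filtration indexed by the subsets $S'\subset S$. The graded piece for $S'$ has the label $\mathcal C$ on $S'$ and $\cK'$ elsewhere. Since $f$ permutes these pieces, only invariant subsets contribute to the trace. The empty set gives the left side. Any other invariant subset has more than $N$ elements.

To bound the weights of such a piece, choose a decomposition with vertex set $P$ in which every point of $S$ lies in its own digon. It need not be invariant under $f$. By Lemma \ref{lem: mE}, a digon labelled $\cK'$ has weights $\ge0$, and a digon labelled $\mathcal C$ has weights $\ge1$. Lower bounds add under gluing, so the piece has normalized weights at least $|S'|>N$.
\end{proof}

\subsection{Discretizing the dynamics}
Fix $N$ and a prime $M>N$. Let $\Lambda_+$ be the rotation of the plane through $2\pi/M$, and let $\Lambda_-=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. We call a periodic orbit, or any of its points, \emph{short} if its period is at most $N$.

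\begin{definition}
An \emph{$N$-standard system} is a tuple $(\Sigma,P,f,\eps)$ as above, where $f$ is an area-preserving diffeomorphism with finitely many short orbits. We require area-preserving charts along each short orbit in which every step of $f$ is $\Lambda_+$, or every step is $\Lambda_-$. The orbits in $P$ must be short, with model $\Lambda_+$. The \emph{type} of a short orbit is $\eps_p$ if it lies in $P$, and is $+$ or $-$ otherwise.
\end{definition}

The short orbits form a link in the mapping torus $Y_f$. We frame it using the one-parameter group through $\Lambda_\pm$. For type $-$, this is the framing by an eigenline.

\begin{lemma}\label{lem: standard}
Every element of $\Mod(\Sigma,P)$ has an $N$-standard representative.
\end{lemma}

\begin{proof}
Start with an area-preserving representative that equals $\Lambda_+$ near $P$. Suppose that the orbits of period less than $k$ are standard. After a generic perturbation away from them, the orbits of period $k$ are nondegenerate. After a further $C^1$-small perturbation, their return maps are linear near the orbits.

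The set of matrices in $\mathrm{SL}_2(\mathbb R)$ without the eigenvalue $1$ has two components, which contain $\Lambda_+^k$ and $\Lambda_-^k$. So each return map can be moved to one of these by finitely many $C^1$-small area-preserving perturbations, supported in successively smaller discs. By nondegeneracy, these create no new orbits of period at most $k$.
\end{proof}

In the next two lemmas, fix finitely many $N$-standard systems and a small parameter $\eta>0$. Implied constants do not depend on $\eta$. We call a choice \emph{uniform} if, in a chart of some fixed radius around each short periodic point, it depends only on the type of that point and not on the system.

We will use the following consequence of compactness. A closed pseudo-orbit of length at most $N$, with errors $O(\eta)$, lies arbitrarily close to a short orbit once $\eta$ is small.

\begin{lemma}\label{lem: vertices}
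For each system there are a finite set $S\subset\Sigma\setminus P$, a homeomorphism $f'$ and a decomposition $\cT$ with vertex set $P\cup S$, all uniform, with the following properties. The map $f'$ is isotopic to $f$ relative to $P$, is within $O(\eta)$ of $f$, and equals $f$ near the short orbits. It permutes $S$, with all orbits longer than $N$. The cells of $\cT$ have diameter $O(\eta)$.
\end{lemma}

\begin{proof}
We adapt Lax's approximation argument \cite{Lax}. Let $\eta'\ll\eta$. For $\Lambda_-$, take as model set $\eta'\ZZ^2\setminus0$. For $\Lambda_+$, take the points of $\eta'\ZZ^2$ in an open sector of angle $2\pi/M$, together with their rotates. Both sets are invariant and contain no short orbit.

Let $D$ be the union of coordinate discs of a fixed radius around the short periodic points. Choose $S$ equal to the model sets on $D\cup f(D)$, and equidistributed with density $\eta'^{-2}$ as $\eta'\to0$. Arrange that components permuted by $f$ contain equally many points of $S$. Then $f$ maps $S\cap D$ bijectively to $S\cap f(D)$.

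Partition $\Sigma\setminus f(D)$ into cells of diameter at most $\eta$, independently of $\eta'$. We match each $s\in S\setminus D$ with a point of $S\setminus f(D)$ in the cell of $f(s)$ or in an adjacent cell. To check Hall's condition, work in one component and let $U$ be a nonempty union of cells. If $U$ contains all the cells, the two counts agree. Otherwise, adding the adjacent cells strictly increases the area. As $f$ preserves area, the enlarged set contains more points of $S$ than $f^{-1}(U)$ does, once $\eta'$ is small. So the matching exists.

Move each $f(s)$ to its partner along a short path in unit time, keeping $S\cap f(D)$ fixed. For generic paths there are no collisions. Extend the velocities to a time-dependent vector field of size $O(\eta)$, supported near the paths, and compose $f$ with its flow to get $f'$. A short orbit of $f'$ in $S$ would be a pseudo-orbit of $f$. It would then lie in a model set, which is impossible.

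Finally, take a triangulation of mesh $O(\eta)$ with vertices in $S$, choosing it first in the model charts, and subdivide it at the remaining points of $P\cup S$.
\end{proof}

Partition $\Sigma$ uniformly into \emph{bricks}, the Voronoi cells of an $\eta$-net. For any constant $C$, a greedy colouring with a bounded number of colours makes distinct bricks of the same colour at least $C\eta$ apart. We take $C$ large, and colour the model charts first.

\begin{lemma}\label{lem: rounds}
The decomposition $f'(\cT)$ can be changed into $\cT$, uniformly, in a bounded number of rounds. Each round changes the decomposition only inside regions of diameter $O(\eta)$ with disjoint interiors.
\end{lemma}

\begin{proof}
We use the surgery of arcs from \cite{Ha}. Put the two decompositions in general position, and orient the edges of $\cT$. For a set $\Omega$ of these edges, superimpose $\Omega$ on $f'(\cT)$. The crossings cut each edge of $\Omega$ into segments. Contract all of these segments except the first one on each edge.

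The contracted set is a forest in which every tree contains exactly one point of $P\cup S$. So the result is a decomposition $\cT_\Omega$ with vertex set $P\cup S$. Its cells have diameter $O(\eta)$, independently of $\Omega$. Adding an edge to $\Omega$ changes $\cT_\Omega$ only within distance $O(\eta)$ of that edge.

Start with $\Omega=\emptyset$, and in each round add the edges whose tails lie in the bricks of one colour. At the end $\cT_\Omega$ refines $\cT$. One more round removes the extra edges inside each face of $\cT$.
\end{proof}

\subsection{The localization theorem}
Given a colouring $\lambda$ of the short orbits by objects of $\cZ$, let $\langle Y_f;\lambda\rangle$ be the Turaev--Viro invariant of $Y_f$ with this coloured framed link \cite{BK,TV}. It is the trace of $f$ on the state space of $\Sigma$ with the corresponding insertions. We extend it multilinearly to colours in $K(\cZ)\otimes\CC[[v]]$.

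\begin{theorem}\label{thm: local}
Let finitely many $N$-standard systems be given. For $k\le N$ there are elements $\lambda_{+,k}$, $\lambda_{-,k}$ and $\lambda_{\eps,k}$ of $K(\cZ)\otimes\CC[[v]]$, congruent modulo $v^k$ to $1$, $1$ and $\eps I_c$, such that each of the systems satisfies
$$\mathsf L_c(P,f,\eps)\equiv\langle Y_f;\lambda\rangle\pmod{v^{N+1}} .$$
Here each short orbit is coloured according to its type and its period $k$.
\end{theorem}

\begin{proof}
Apply Lemmas \ref{lem: vertices} and \ref{lem: rounds}. By Proposition \ref{prop: erase}, we may compute the trace of $f'\eps$ on $V_c(\Sigma,P\cup S)$, with $e_0$ at every point of $S$.

\emph{A chain model.} The category $\cH_c$ is the category of graded dg modules over the endomorphism algebra $H$ of the images of the $B_x$, $x\in c$. By Proposition \ref{prop: lowest} we can choose $H$ with finite-dimensional weight spaces, weights $\ge0$, and $H_0=\CC^c$. Similarly, choose a module $F_{\rm edge}$ representing $\ev$, and minimal semi-free models $H^{\otimes m}\otimes F_m$ of the objects $M^c$ for $m$-gons. Add $(m-2)a$ to the weights of $F_m$. Then $F_{\rm edge}$ and the $F_m$ have finite-dimensional weight spaces and weights $\ge0$. Their weight $0$ parts are the string-net data.

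Let $\mathcal D$ be a decomposition, with an orientation of each edge and a first corner in each face. The normalized complex $V_c$ is represented by a complex $C(\mathcal D)$. Its underlying space is the tensor product, over copies of $H_0$, of one $F_m$ for each face and one $F_{\rm edge}$ for each edge.

Let $R$ be a region, that is, a marked surface glued from some of the faces. Its faces and interior edges give a semi-free model of $M_R^c$. A change of the decomposition or its markings inside $R$ gives a morphism between two such models in the derived category. So does the action of idempotents at interior vertices of $R$. By semi-freeness this morphism is represented by a map of modules. We call the induced operator on $C(\mathcal D)$ a \emph{gate}. It replaces the tensor factors inside $R$, multiplies those on $\partial R$ by elements of $H$, and leaves the others alone. It conserves the total weight. We choose the markings and the gates uniformly.

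Our operator is now the tautological isomorphism $C(\cT)\to C(f'(\cT))$, followed by a bounded number of rounds of gates of diameter $O(\eta)$. First come the rounds of Lemma \ref{lem: rounds}. Then, for each colour, one round applies the idempotents at the vertices in the bricks of that colour.

\emph{Following the weight.} The trace is the contraction of a closed network of gates, drawn in $Y_f$. Expand it according to the weight of every tensor factor at every stage. A nonzero term is a flow of nonnegative integers through the network, conserved at each gate. Such a flow is a sum of closed directed paths. If the term has total weight at most $N$, each path winds at most $N$ times around the base circle. It therefore gives a closed pseudo-orbit of $f$ with errors $O(\eta)$, and so lies close to a short orbit.

Fix a thin neighbourhood $K_\gamma$ of each short orbit $\gamma$, well inside the region where all choices are uniform, and take $\eta$ small. Modulo $v^{N+1}$, we may restrict every factor outside $\bigcup K_\gamma$ to weight $0$. The trace is then the contraction of the weight $0$ network outside $\bigcup K_\gamma$ with one tensor for each $\gamma$, obtained by summing over all weights inside $K_\gamma$. This factorization introduces no signs, since the weight $0$ factors are even. The tensor for $\gamma$ depends only on the type and the period $k$ of $\gamma$. A closed path in $K_\gamma$ winds at least $k$ times, so modulo $v^k$ this tensor equals its weight $0$ part.

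\emph{The weight $0$ network.} By Proposition \ref{prop: lowest}, a change of decomposition acts in weight $0$ by the canonical identification of string-net spaces. This is a composite of elementary moves, each given by the Turaev--Viro weight of a $3$-cell.

By Lemma \ref{lem: mE}, the idempotent $e_0$ forces the component of the unit at a vertex to be $B_d$. On that component it is the plaquette projector of the fusion category $J_d=B_d\otimes J\otimes B_d$. This projector is the state sum of the cells joining the star of the vertex to a new vertex above it \cite{Ki}.

Every point of $S$ receives $e_0$ once on each passage around the base circle. Hence, after enlarging the $K_\gamma$ by the gates within one such passage, the network outside them is the Turaev--Viro state sum of $J_d$ for a cell decomposition of that part of $Y_f$.

Choose disjoint tubular neighbourhoods of the short orbits, containing the $K_\gamma$ and contained in the uniform region. The state sum is unchanged by subdivision away from the $K_\gamma$, so we may assume that their boundary tori are subcomplexes. The state sum of each solid torus, with its tensor inserted, is a vector in the Turaev--Viro space of its boundary. Colouring the framed core identifies this space with $K(\cZ)\otimes\CC$. We define $\lambda_{+,k}$, $\lambda_{-,k}$ and $\lambda_{\eps,k}$ to be these vectors. The gluing formula \cite{BK,TV} gives the congruence. In weight $0$, the solid torus is empty for types $\pm$, and has its core coloured by $\eps I_c$ for type $\eps$.
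\end{proof}

\section{Euler products}\label{sec: euler}

The Euler product of the introduction satisfies a formula of the same shape as Theorem \ref{thm: local}, with explicit colours.

\begin{prop}\label{prop: zeta}
Let $f$ be an $N$-standard representative of $\varphi\in\Mod(\Sigma,P)$. Colour the points of $P$ by $I_c$, and each orbit of type $\pm$ and period $k$ by $A_c(t^k)^{\pm1}$. Then the trace of $\varphi$ on $\EE_c$ is congruent modulo $t^{N+1}$ to the invariant of $Y_f$ with this colouring.
\end{prop}

\begin{proof}
Only configurations of $j\le N$ points matter. Extend $\cV_j$ by zero to $\Sigma^j$. We apply the Lefschetz formula to $f^{-1}$ composed with each element of $S_j$, and average. First compose $f$ with a small radial dilation near the orbits modelled on $\Lambda_+$, so that $f^{-1}$ contracts there. This creates no short orbits.

The fixed points are the invariant configurations, with multiplicities, supported on short orbits. Near each of them the map is linear and hyperbolic, and the sheaf is conic. By \cite{GM}, the local term is the trace on the compactly supported cohomology of the expanding subspace. This subspace is a product over the orbits.

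At a contracting orbit we get the stalk, which vanishes if two points collide or if a point meets $P$. So a point of $P$ keeps the colour $I_c$. An orbit of type $+$ is empty or occupied once, for a total colour $1+\bar A_c(t^k)$.

Suppose that an orbit of type $-$ is occupied $m$ times. Modulo permutations, the expanding subspace meets the configuration space in one open cell, a product of $k$ cells of dimension $m$. Its cohomology lies in degree $km$, and the cyclic permutation of the factors has sign $(-1)^{m(k-1)}$. The contribution is therefore $(-1)^m$ times that of $m$ copies of the orbit, pushed off along an eigenline and coloured by $\bar A_c(t^k)$. The sum over $m$ is $A_c(t^k)^{-1}$.
\end{proof}

It remains to show that the colours in Theorem \ref{thm: local} are these. We test the theorem on systems whose traces we already know.

\subsection{The local factors}
Let $g,n\ge2$ and $m\ge0$. Take a closed $1$-form on a genus $g$ surface with $2g-2$ saddles and no other zeros. Modify it in flow boxes to create $n+m$ centres of the same rotation sense, each with a new saddle. Choose the area form so that the time-one map $f_0$ of the dual vector field is $\Lambda_\pm$ near the zeros. Make the area form so large elsewhere that every nonconstant closed flow line has period greater than $N$.

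Take $n$ of the centres as vertices, with idempotents $\eps_1,\dots,\eps_n$. We allow $\eps_i=1$, and one primitive idempotent for each $E\in\Irr W$. Put $R_\eps=\sum_E\tr(\eps,E)R_E$. For $k\le N$, the map $(x,j)\mapsto(f_0(x),j+1)$ on $k$ copies of the surface defines an $N$-standard system, which we call a \emph{test system}.

The trace of a test system on $V_c^{\otimes k}$ is the trace of $(f_0\eps)^k$ on $V_c$, evaluated at $v^k$. Since $f_0$ is isotopic to the identity, the sum of these traces over all cells is $\Tr(\eps\mid V)$, evaluated at $v^k$. The Frobenius formula computes this as
$$\sum_\rho d_\rho(t^k)^{2-2g-n}\prod_i\langle R_{\eps_i},\rho\rangle,$$
where $\rho$ runs over the unipotent characters.

On the other hand, the mapping torus is the product of the surface with a circle. The link is vertical, with the product framing. By the Verlinde formula, its invariant is $\sum_\psi D_\psi^{1-g}\prod_\gamma\psi(\lambda_\gamma)$. Here $\psi$ runs over the ring homomorphisms $K(\cZ_c)\to\CC$, and $D_\psi=S_{0\psi}^2$ is a nonzero constant given by the $S$-matrix. Put
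$$x_\psi=t^{-ka_c}\psi(\lambda_{-,k}),\qquad y_\psi=\psi(\lambda_{+,k}\lambda_{-,k}).$$
Theorem \ref{thm: local}, applied to all cells, then says that the following identity holds up to an order that tends to infinity with $N$:
\begin{equation}\label{eq: test}
\sum_{c,\psi}\Big(\frac{x_\psi^2}{D_\psi}\Big)^{g-1}y_\psi^m\prod_{i=1}^nx_\psi\,\psi(\lambda_{\eps_i,k})=\sum_\rho d_\rho(t^k)^{2-2g}\prod_{i=1}^n\frac{\langle R_{\eps_i},\rho\rangle}{d_\rho(t^k)} .
\end{equation}

\begin{lemma}\label{lem: unique}
Fix $k$. Suppose that for every cell we are given power series $\lambda_{+,k}$, $\lambda_{-,k}$, $\lambda_{\eps,k}$ over some field containing $\CC$, with constant terms $1$, $1$, $\eps I_c$. If they satisfy all the identities \eqref{eq: test} exactly, then $\lambda_{\pm,k}=A_c(t^k)^{\pm1}$ and $\lambda_{\eps,k}=\eps I_c$.
\end{lemma}

\begin{proof}
The parameters $g-1$, $m$ and the multiset $\{\eps_i\}$ range over an ideal in a free commutative monoid. Each summand of \eqref{eq: test} is a multiplicative character of this ideal. None of these characters is zero: on the left because $m_{E_0}=1$, and on the right by \eqref{eq: degree}. A nonzero character of the ideal extends uniquely to the monoid. By linear independence of characters, there is a bijection $(c,\psi)\leftrightarrow\rho$ such that
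\begin{equation}\label{eq: match}
(x_\psi d_\rho)^2=D_\psi,\qquad y_\psi=1,\qquad\psi(\lambda_{\eps,k})=\frac{\langle R_\eps,\rho\rangle}{x_\psi d_\rho},
\end{equation}
where $d_\rho=d_\rho(t^k)$.

By the first equation, $x_\psi d_\rho$ is constant. By the third, $\lambda_{\eps,k}$ is constant, so it equals $\eps I_c$. Then \eqref{eq: degree} gives
$$\sum_E\beta_E(t^k)\,\psi(m_E)=\frac{d_\rho}{x_\psi d_\rho}=\frac1{x_\psi}.$$
Since the homomorphisms $\psi$ separate the points of $K(\cZ_c)\otimes\CC$, this says that $\lambda_{-,k}^{-1}=A_c(t^k)$. The equation $y_\psi=1$ gives $\lambda_{+,k}$.
\end{proof}

\begin{theorem}\label{thm: cell}
Let $\Sigma$ be connected, with $\chi=\chi(\Sigma\setminus P)<0$. As graded virtual representations of $\Mod(\Sigma,P)$,
$$[V_c(\Sigma,P)]=t^{a_c\chi}\,\EE_c .$$
Moreover, the objects $m_E$ with $E\in\Irr_c$ are simple and pairwise distinct.
\end{theorem}

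\begin{proof}
Fix $\varphi$ and an integer $N'$. For $k\le N'$, regard the nonconstant coefficients of the series $\lambda$ as unknowns. Comparing coefficients in \eqref{eq: test} gives countably many polynomial equations in them. By Lemma \ref{lem: unique} and the Nullstellensatz, finitely many of these equations already force the conclusion of the lemma modulo $v^{N'+1}$.

Choose $N$ large. Apply Theorem \ref{thm: local} to an $N$-standard representative of $\varphi$ with $\eps=1$, together with the test systems for these finitely many equations. The resulting colours satisfy the equations. So for $k\le N'$ they agree with the colours of Proposition \ref{prop: zeta} modulo $v^{N'+1}$. This also holds for $k>N'$, since both sets of colours reduce to the same constants modulo $v^k$.

By Proposition \ref{prop: zeta} and Remark \ref{rem: spherical}, $\mathsf L_c(P,\varphi,1)$ agrees with the trace of $\varphi$ on $\EE_c$ modulo $v^{N'+1}$. As $N'$ and $\varphi$ are arbitrary, and characters determine virtual representations, the first claim follows.

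Any one equation can be added to our finite list, so the explicit colours satisfy all the identities \eqref{eq: test}. Therefore \eqref{eq: match} holds for them. Using Lemma \ref{lem: mE}, we get
$$\dim\Hom(1,m_E\otimes m_{E'})=\sum_\psi D_\psi\,\psi(m_E)\psi(m_{E'})=\langle R_E,R_{E'}\rangle=\delta_{EE'}$$
for $E,E'\in\Irr_c$. Since $I_c$ is self-dual, this gives the second claim.
\end{proof}

Equation \eqref{eq: match} also identifies the rows of the $S$-matrix indexed by the $m_E$. Up to a sign in each column, they are the rows $(\langle R_E,\rho\rangle)_\rho$ of Lusztig's Fourier matrix.

\subsection{Back to the character variety}\label{subsec: back}
Assume again that $G$ has connected centre. Taking the monodromies at $P$ modulo the unipotent radical of $B$ gives a map $\mathrm{mon}:\cX(\Sigma,P)\to T^n$, which is invariant under $\Mod(\Sigma,P)$. Since each $\sigma_i$ has centralizer $T$, its fibre over $(\sigma_1,\dots,\sigma_n)$ is $\fM$.

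For a character $\theta$ of $T(\FF_q)$, let $\cL_\theta$ be the corresponding rank one local system on $T$. Let $\Phi_\theta$ be the set of roots on whose coroots $\theta$ is trivial. Because the centre is connected, the stabilizer of $\theta$ in $W$ is the Weyl group of $\Phi_\theta$. Let $G_\theta$ be the split group with maximal torus $T$ and roots $\Phi_\theta$, and let $V^{G_\theta}(\Sigma,P)$ be the complex $V(\Sigma,P)$ for this group.

\begin{prop}\label{prop: endoscopy}
The complexes
$$R\Gamma_c\big(\cX(\Sigma,P),\mathrm{mon}^*\cL_\theta^{\boxtimes n}\big)^\vee[2b\chi](b\chi)\qquad\text{and}\qquad V^{G_\theta}(\Sigma,P)$$
have isomorphic cohomology as graded representations of $\Mod(\Sigma,P)$. On both, Frobenius has eigenvalue $q^{w/2}$ in weight $w$.
\end{prop}

\begin{proof}
Lemma \ref{lem: glue} holds, with the same proof, for the category $\cH_\theta$ of sheaves on $G$ that are $(B,\cL_\theta)$-equivariant on both sides. Closing up the corners around a vertex then inserts $\cL_\theta^{\pm1}$ on the monodromy. The sign is immaterial, since $\Phi_\theta=\Phi_{\theta^{-1}}$.

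By Lusztig and Yun \cite[Theorem 1.3]{LY}, $\cH_\theta$ is monoidally equivalent to the Hecke category of $G_\theta$. The equivalence respects simple perverse sheaves and Frobenius structures. In particular (A) holds for $\cH_\theta$, which gives the claim about eigenvalues.

By purity, the algebra $\bigoplus\Hom^*(B_x,B_y)$ and the modules attached to polygons are formal. Morphisms between pure modules in the graded derived category are determined by their effect on cohomology. This applies to rotating a polygon and to merging two polygons, and every change of decomposition is a composite of these moves and their inverses. So the representation depends only on the graded monoidal category of the $B_x$ and its pivotal structure.

This pivotal structure is unique. Two of them differ by a monoidal automorphism of the identity functor. It acts on $B_s$, for a simple reflection $s$ of $G_\theta$, by a nonzero scalar. This scalar equals its square, because $B_s$ occurs in $B_s*B_s$. The $B_s$ generate the category, so the automorphism is trivial.
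\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: intro}]
Fix $\varphi$. It acts on the representation variety through an automorphism of the free group $\pi_1(\Sigma\setminus P)$. By spreading out, we may compute its weight-graded trace over a finite field of large characteristic, over which the $\sigma_i$ satisfy the same hypotheses. We may also replace this field by any finite extension.

Let $F$ be the Frobenius. Apply the Grothendieck trace formula to $\mathrm{mon}_!\CC$ with the Weil structure $\varphi^*F$, followed by Fourier inversion on $T(\FF_q)^n$. With all traces alternating, this gives
$$\tr(\varphi^*F\mid H_c^*(\fM))=\frac1{(q-1)^{nr}}\sum_{\theta_1,\dots,\theta_n}\prod_i\theta_i(\sigma_i)^{-1}\,\tr\big(\varphi^*F\mid H_c^*(\cX,\mathrm{mon}^*\boxtimes_i\cL_{\theta_i})\big),$$
where $\cX=\cX(\Sigma,P)$.

If $\theta_i$ and $\theta_j$ are not $W$-conjugate, the category attached to an edge joining $p_i$ to $p_j$ is zero, so the term vanishes. Otherwise, the cohomology depends only on the sheaves on $G/G$ induced from the $\cL_{\theta_i}$, and these depend only on the $W$-orbit. So we may compute it with every $\theta_i$ replaced by $\theta=\theta_1$. By Proposition \ref{prop: endoscopy} and Theorem \ref{thm: cell}, the trace is the value at $t=1/q$ of the rational function
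$$\sum_{c\subset W_\Psi}t^{(b+a_c)\chi}\tr(\varphi\mid\EE_c),\qquad\Psi=\Phi_\theta .$$

For each $\Psi$, the coefficient of this expression in the sum over the $\theta_i$ is
$$|W_\Psi|^{1-n}\sum_{w_2,\dots,w_n\in W}\ \sum_{\Phi_\theta=\Psi}\theta(\sigma_w)^{-1},\qquad\sigma_w=\sigma_1\prod_{i\ge2}w_i(\sigma_i).$$
The characters with $\Phi_\theta\supset\Psi'$ are the characters of the group $(X_*(T)/\ZZ\Psi'^\vee)\otimes\FF_q^\times$. If $\Psi'$ has smaller rank than $\Phi$, then $\sigma_w$ is nontrivial in this group by genericity, and the sum over these characters vanishes. If $\Psi'$ has full rank, then after enlarging the field $\sigma_w$ is trivial in this group, and the group has order $(q-1)^z|(X_*(T)/\ZZ\Psi'^\vee)_{\rm tors}|$. By M\"obius inversion, the coefficient is $(q-1)^z\alpha_\Psi[W:W_\Psi]^{n-1}$.

The resulting formula holds over every further extension of the field, so it determines the trace of $\varphi$ in each weight. The graded trace on the dual of $H_c^*(\fM)$ is therefore
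$$(t^{-1}-1)^{z-nr}\sum_\Psi\alpha_\Psi[W:W_\Psi]^{n-1}\sum_ct^{(\nu+r+a_c)\chi}\tr(\varphi\mid\EE_c).$$
By Poincar\'e duality, we pass to $H^*(\fM)$ by multiplying by $t^{\dim\fM}$, where $\dim\fM=-\chi(2\nu+r)-nr+z$. This gives the theorem.
\end{proof}

\begin{remark}
As a check, take $G=\mathrm{SO}_5$ and $g=n=1$, and let $\varphi$ be the elliptic involution. The terms in Theorem \ref{thm: intro} have poles at $t=\pm1$. Their sum is
$$2(1+2t+7t^2+16t^3+20t^4+16t^5+7t^6+2t^7+t^8),$$
a palindromic polynomial of degree $\dim\fM$.
\end{remark}

We can now justify \eqref{eq: G2}. The middle cell of $G_2$ has two Duflo involutions, so $I_c$ has dimension $2|S_3|=12$. Its family consists of the special representation, a second two-dimensional representation and two characters. Their fake degrees are $t+t^5$, $t^2+t^4$, $t^3$ and $t^3$. The nonunit simple objects of $\cZ_c$ with trivial twist are $\tau$, $\kappa$, $\kappa'$ and the sign character, of dimensions $3,2,2,1$. As the $m_E$ are simple and distinct, the only possibility is $I_c=2\cdot1+2\tau+\kappa+\kappa'$.

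\begin{proof}[Proof of Corollary \ref{cor: intro}]
We first bound the eigenvalues of a Dehn twist on the groups $H^*_c(\Conf_j,\cV_j)$, for any cell. Support the twist in an open annulus, and stratify the configuration space by the set of points lying in the annulus. On each stratum the twist is isotopic to the identity, by rotating one end of the annulus. What remains is the action on $\cV_j$ of the Dehn twist about that end. So the eigenvalues are twists of simple objects of $\cZ_c$, or their inverses, and their orders divide $2|\Gamma_c|$.

Among the cells of all the groups $W_\Psi$, only the cell of $W$ named in the corollary has $\ell\mid|\Gamma_c|$. For this cell $\nu-a_c=h$, and $\alpha_\Phi=1$. This gives the formula in (1). The constant term of $\EE_c$ is an actual representation. It contains $\CC[\Hom(\pi_1\Sigma,\Gamma)/\Gamma]$, because $I_c$ contains the unit. Finally, consider the homomorphism sending one standard generator of $\pi_1\Sigma$ to an $\ell$-cycle and the others to $1$. Its orbit under the Dehn twist about that generator has length $\ell$, so exotic constituents exist.

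For (2), let $\Pi\cong\pi_1(\Sigma)$ be the point-pushing subgroup, and consider the coefficient of $t^{5(2g-1)+1}$ in Theorem \ref{thm: intro}. The terms with trivial $\Gamma_c$ are virtual representations of $\mathrm{Sp}_{2g}(\ZZ)$. By \eqref{eq: G2}, all remaining terms have finite image, except for $H^1_c$ of $\Sigma\setminus p_1$ with $I_c$ at $p_1$ and $\tau$ at the moving point. This group has as a quotient $H^1(C_{p_1})$, where $C_{p_1}\to\Sigma$ is the smooth compact curve parametrizing $S_3$-covers with transposition monodromy at $p_1$ and at one further point.

The map $C_{p_1}\to\Sigma$ is unramified away from $p_1$, and it is ramified over $p_1$. To see the latter, take a cover for which the monodromies along one handle generate $S_3$ and the two transpositions are distinct. A loop around $p_1$ conjugates the two transpositions by their product and fixes the other generators, so it changes the isomorphism class.

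By the theorem of de Franchis, the curves $C_{p_1}$ vary in moduli as $p_1$ moves. By the Torelli theorem, $\Pi$ therefore acts on $H^1(C_{p_1})$ with infinite image, and this action is semisimple by Deligne's theorem. So $\Pi$ has infinite image on some irreducible constituent. This constituent cannot cancel against the other terms, and hence it occurs in $H^*(\fM)$. On the other hand, a finite index subgroup of $\Pi$ acts trivially on the homology of any finite unbranched cover. The two kernels are therefore not commensurable.
\end{proof}

\end{document}
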